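# Equations for local models: flatness at Iwahori level and wild ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Local models of Shimura varieties are defined as flat closures, and it is a long-standing problem to describe them by moduli conditions. Lourenço, Richarz, Viehmann and Wedhorn recently proposed a Tannakian description and proved it topologically for essentially tamely ramified groups. We give explicit conditions of this kind that define the local model *as a scheme*, for split groups of every type and minuscule cocharacters, at Iwahori level and in every residue characteristic. This includes $E_6$ and $E_7$. We also prove the topological description for arbitrary parahorics and cocharacters with no tameness hypothesis.

## 1. Introduction

### 1.1. The problem and previous results

Let $F$ be a non-archimedean local field with integers $O$ and uniformizer $\pi$. Let $G$ be a connected reductive $F$-group, $\mathcal G$ a parahoric model, and $\mu$ a conjugacy class of cocharacters. The local model is the closure of the Schubert variety of $\mu$ in a Beilinson–Drinfeld Grassmannian [PZ, AGLR]. This definition does not say what its points are. Finding a moduli description has been a central problem since the naive one was found not to be flat; see [PRS]. In [AGLR] it is called "an interesting and difficult problem that maybe does not have a uniform solution".

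Scheme-theoretic descriptions are known case by case for classical groups. Examples are Görtz's theorems for linear and symplectic groups [Gö] and the theorem of Yang, Zachos and Zhao in PEL type D [YZZ].

The best uniform result is due to Lourenço, Richarz, Viehmann and Wedhorn [LRVW]. A point of the Grassmannian is a $\mathcal G$-torsor $\mathcal E$ trivialized away from a divisor $\xi=0$. Following Finkelberg and Mirković, they impose
$$\xi^{m(\mathcal V)}\,\mathcal V\subset \mathcal V_{\mathcal E}\tag{$*$}$$
for all $\mathcal V$ in a set $J$ of representations of $\mathcal G$. Here $m(\mathcal V)$ is the largest $\mu$-weight of $\mathcal V$; a variant is used when the reflex field is ramified. This defines a v-sheaf $\mathbb M^J_{\mathcal G,\mu}$ containing the v-sheaf local model $\mathbb M_{\mathcal G,\mu}$.

Let $\Gamma$ be the inertia group. Assume that $G_{\rm der}$ is simply connected and that $\pi_1(G)_\Gamma$ is torsion-free; both can be arranged by a central extension. They prove:

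* If $G$ is essentially tamely ramified, then $\mathbb M^J_{\mathcal G,\mu}=\mathbb M_{\mathcal G,\mu}$ for a finite set $J$ of parahoric induced modules $\mathcal V_{\chi,B}$ [LRVW, Theorem 1.3].
* For every $G$, a finite set $J_{\min}$ gives the correct generic fibre, and a special fibre contained in the *permissible* locus [LRVW, Theorem 1.4].

Two questions remain. First, v-sheaves do not see nilpotents, so these theorems give only topological flatness. The scheme structure is left open there. Second, the special fibre of the local model is the *admissible* locus, which can be smaller than the permissible one [HN, Sa]. So the description is open for wildly ramified groups in residue characteristics 2 and 3.

### 1.2. A flat moduli problem

Let $G$ be split reductive over $\mathbb Z$ with $G_{\rm der}$ simply connected. Fix a split maximal torus, a Borel subgroup and a parabolic subgroup $T\subset B\subset Q$. **We take $\mu$ to be the antidominant representative of its class.**

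Let $\mathcal G$ be the dilatation of $G_{\mathbb Z[u]}$ along $Q$ in the fibre $u=0$. This is the Pappas–Zhu group scheme of the parahoric subgroup $\{g\in G(O): g \bmod \pi\in Q\}$. The Iwahori case is $Q=B$.

For a $\mathbb Z[z]$-algebra $R$ put $\xi=z-u\in R[u]$. Let $\mathrm{Gr}_{\mathcal G}(R)$ classify $\mathcal G$-torsors $\mathcal E$ over $R[u]$ with a trivialization over $R[u,\xi^{-1}]$. The local model of [PZ] is the closure of the orbit of $\xi^\mu$ in the base change of $\mathrm{Gr}_{\mathcal G}$ along $\mathbb Z[z]\to O$, $z\mapsto\pi$.

For a dominant weight $\lambda$, define inside $\mathbb Q[G]=\bigoplus_\nu V_\nu^*\otimes V_\nu$
$$F_\lambda=\mathbb Z[G]\cap\bigoplus_{\nu\le\lambda}V_\nu^*\otimes V_\nu,\qquad I_\lambda=\{f\in F_\lambda: f|_Q=0\}.$$
Here $\nu\le\lambda$ means that $\lambda-\nu$ is a sum of simple roots. The module $F_\lambda$ is free of finite rank, $G$ acts on it by right translation, and $I_\lambda$ is a $Q$-stable direct summand of the underlying $\mathbb Z$-module. Therefore
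$$\mathcal F_\lambda=F_\lambda[u],\qquad \mathcal I_\lambda=I_\lambda+uF_\lambda[u]$$
are representations of $\mathcal G$. Their smallest $\mu$-weight is $\langle\lambda,\mu\rangle$.

Let $\Lambda$ consist of lifts $\varpi_1,\dots,\varpi_r\in X^*(T)$ of the fundamental weights, a basis of $X^*(G)$, and the negatives of that basis.

**Theorem A.** *Let $\mu$ be minuscule. Let $M\subset\mathrm{Gr}_{\mathcal G}$ be the subfunctor defined by*
$$(\mathcal F_\lambda)_{\mathcal E}\subset\xi^{\langle\lambda,\mu\rangle}\,\mathcal F_\lambda\otimes R,\qquad(\mathcal I_\lambda)_{\mathcal E}\subset\xi^{\langle\lambda,\mu\rangle}\,\mathcal I_\lambda\otimes R\qquad(\lambda\in\Lambda).\tag{1}$$
*Then $M$ is a flat projective $\mathbb Z[z]$-scheme, and its base change along $z\mapsto\pi$ is the local model. Moreover, its points satisfy $(*)$ for every representation of $\mathcal G$.*

The conditions (1) are $(*)$ for the duals of $\mathcal F_\lambda$ and $\mathcal I_\lambda$. After an unramified base change and a central extension, the theorem covers the Iwahori level for every group that splits over $\breve F$. To my knowledge it is the first uniform scheme-theoretic moduli description at this level, and the first flat one there for $E_6$ and $E_7$.

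### 1.3. Wild ramification

Return to the setting of §1.1. Let $T$ be the centralizer of a maximal $\breve F$-split torus whose apartment contains the facet of $\mathcal G$, as in [LRVW].

**Theorem B.** *Let $G$ be any connected reductive $F$-group with $G_{\rm der}$ simply connected and $\pi_1(G)_\Gamma$ torsion-free. Let $\mathcal G$ and $\mu$ be arbitrary. Let $J$ consist of $J_{\min}$ and the modules $\mathcal V_{\chi,B}$, where $B$ runs over the Borel subgroups of $G_{\breve F}$ containing $T$, and $\chi$ runs over finitely many generators of the rational cone of $\Gamma$-invariant dominant characters. Then*
$$\mathbb M^J_{\mathcal G,\mu}=\mathbb M_{\mathcal G,\mu}.$$

Thus every v-sheaf local model has a finite Tannakian moduli description, as proposed in [LRVW].

We make no claim about scheme structure for ramified groups, or for parahorics that lie in no hyperspecial subgroup over $\breve F$. Nor do we decide whether the induced modules of [LRVW] could replace ours in Theorem A.

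### 1.4. The method

Our starting point is Sauermann's proof that permissible does not imply admissible in types $E_6$ and $E_7$ [Sa]. She uses the criterion of He and Lam [HL]: for dominant $\nu$ and a minimal coset representative $w_1$, the element $w_2t_\nu w_1^{-1}$ is $\nu$-admissible exactly when $w_2\le w_1$. She decides this comparison by cancelling simple reflections one at a time, and finds that the convexity conditions do not detect it.

For Theorem A we turn the comparison $w_2\le w_1$ into equations. It describes the boundary of $B$ in the closed orbit of the wonderful compactification. We lift the equations of that boundary using results of Brion and Polo [BP]. The link between local models and wonderful compactifications goes back to Faltings and Pappas (see [PRS, §8]) and to He [He].

For Theorem B we obtain a Bruhat inequality between very long elements from the Gauss decomposition of one generic group element. We then cancel as Sauermann does. Translating deep into a chamber is a device of [HN, HH], and generic valuations of minors appear in [Ka]. The quantum Bruhat graph and the character formulas used in [LRVW] are not needed.

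## 2. Equations for the closure of a parabolic subgroup

We use the notation of §1.2. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, and embed $T_{\rm ad}$ in $\mathbb A^r$ by the coordinates $\alpha_i^{-1}$. A function $f\in\mathbb Z[G]$ lies in $F_\lambda$ exactly when
$$\tilde f(a,t,b)=\lambda(t)^{-1}f(atb)$$
is a regular function on $G\times\mathbb A^r\times G$. Indeed, all weights of $V_\nu$ are $\le\lambda$ exactly when $\nu\le\lambda$.

In this section $k$ is an algebraically closed field. Let $X$ be the wonderful compactification of $G_{{\rm ad},k}$, and let $\overline Q\subset X$ be the closure of the image of $Q$. We use three groups of published facts.

**(X) The compactification** [BK, §6.1]. The variety $X$ is smooth and projective. The map $T_{\rm ad}\to X$ extends to $\mathbb A^r$, and $(a,t,b)\mapsto atb$ is a smooth surjection $G\times\mathbb A^r\times G\to X$. The unique closed orbit is $Y=G/B\times G/B^-$, with $(a,0,b)\mapsto(aB,b^{-1}B^-)$. It is the transversal intersection of the $r$ boundary divisors.

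For dominant $\lambda$ there is a line bundle $L_\lambda$ whose sections are the $f\in k[G]$ with $\tilde f$ regular. In a trivialization, $\tilde f$ is the pullback of the section. The dimension of $H^0(X,L_\lambda)$ is independent of $k$. If $P_i$ is the maximal parabolic attached to $\varpi_i$, then $L_{\varpi_i}|_Y$ is the pullback of an ample bundle along
$$p_i:Y\to G/P_i\times G/P_i^-.$$

**(Q) Large Schubert varieties** [BP]. The variety $\overline Q$ is Cohen–Macaulay. The scheme $Z=\overline Q\cap Y$ is reduced, has pure codimension $r$ in $\overline Q$, and equals
$$Z=\bigcup_{w\in W}\overline{QwB}/B\times\overline{QwB^-}/B^-.\tag{2}$$
Filter $H^0(\overline Q,L_\lambda)$ by the order of vanishing along $Z$. The $j$-th graded piece is $\bigoplus_\nu H^0(Z,L_\nu)$, where $\nu$ runs over the dominant weights such that $\lambda-\nu$ is a sum of $j$ simple roots [BP, Theorem 7]. The same holds for $(X,Y)$, which is the case $Q=G$. These identifications are given by monomials in the equations of the boundary divisors, so they commute with restriction from $X$ to $\overline Q$.

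**(S) Unions of Schubert varieties** [Ra, Li]. In a flag variety, scheme-theoretic intersections of reduced unions of Schubert varieties are reduced. Sections of a dominant line bundle restrict surjectively to such a union, and the dimension of the target is independent of $k$. For an ample line bundle, the sections vanishing on the union generate its ideal sheaf.

The next lemma is the geometric form of the comparison $w_2\le w_1$.

**Lemma 2.1.** *The ideal sheaf of $Z$ in $Y$ is generated by the sections of $L_{\varpi_1}|_Y,\dots,L_{\varpi_r}|_Y$ that vanish on $Z$.*

*Proof.* By (S), the sections of $L_{\varpi_i}|_Y$ vanishing on $Z$ cut out the reduced union of Schubert varieties $p_i^{-1}p_i(Z)$. Again by (S), the intersection $Z'=\bigcap_ip_i^{-1}p_i(Z)$ is reduced. Both $Z$ and $Z'$ are stable under $B\times B$, and $Z\subset Z'$. It therefore suffices to compare their $T\times T$-fixed points.

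Let $W_Q$ and $W_i$ be the Weyl groups of $Q$ and $P_i$. By (2),
$$(w_2B,w_1B^-)\in Z\iff \min(W_Qw_2)\le\max(W_Qw_1).\tag{3}$$
For $Q=B$ this reads $w_2\le w_1$.

Suppose $(w_2B,w_1B^-)\in Z'$. Put $v_2=\min(W_Qw_2)$ and $v_1=\max(W_Qw_1)$, and fix $i$. The fibre of $p_i$ through this point meets $Z$, so it contains a fixed point of $Z$. By (3) there are $y_2\le y_1$ with $y_j\in W_Qw_jW_i$. The projection $W\to W/W_i$ preserves the Bruhat order, so
$$v_2W_i\le y_2W_i\le y_1W_i\le v_1W_i.$$
This holds for every $i$. Deodhar's criterion [De, Lemma 3.6] gives $v_2\le v_1$, so the point lies in $Z$. ∎

**Proposition 2.2.** *The ideal sheaf of $\overline Q$ in $X$ is generated by $I_{\varpi_1}\otimes k,\dots,I_{\varpi_r}\otimes k$.*

*Proof.* Let $K_\lambda$ be the kernel of the restriction map $H^0(X,L_\lambda)\to H^0(\overline Q,L_\lambda)$. By (Q), the associated graded map is the direct sum of the maps
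$$H^0(Y,L_\nu)\to H^0(Z,L_\nu),\qquad \nu\le\lambda\text{ dominant}.$$
These are surjective by (S). Since the filtrations are finite, $\operatorname{gr}K_\lambda$ is the direct sum of their kernels. This has two consequences:

1. Every section of $L_\lambda|_Y$ that vanishes on $Z$ lifts to $K_\lambda$.
2. The dimension of $K_\lambda$ is independent of $k$.

The submodule $I_\lambda$ is saturated in $\mathbb Z[G]$, so $I_\lambda\otimes k$ injects into $K_\lambda$. In characteristic zero this is an equality by definition. By the second consequence it is an equality for every $k$.

Let $\mathcal J$ be the ideal sheaf of $\overline Q$, and let $\mathcal J'\subset\mathcal J$ be generated by the $K_{\varpi_i}$. The $r$ local equations of $Y$ form a regular sequence on $\overline Q$, because $\overline Q$ is Cohen–Macaulay and $Z$ has codimension $r$. Hence $\mathrm{Tor}_1^{\mathcal O_X}(\mathcal O_{\overline Q},\mathcal O_Y)=0$, and $\mathcal J\otimes\mathcal O_Y$ is the ideal sheaf of $Z$ in $Y$.

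By the first consequence and Lemma 2.1, $(\mathcal J/\mathcal J')\otimes\mathcal O_Y=0$. By Nakayama's lemma, the support of $\mathcal J/\mathcal J'$ misses $Y$. This support is closed and stable under $B\times B$. If it were nonempty, it would contain a $B\times B$-fixed point, and such a point lies in the closed orbit $Y$. Hence $\mathcal J'=\mathcal J$. ∎

We also need the flatness of the degeneration of the diagonal, for which see also [BP].

**Lemma 2.3.** *The scheme $D=\{(a,x,b)\in G\times X\times G: axb\in\overline Q\}$ is flat over $X$.*

*Proof.* Since $D\cong G\times\overline Q\times G$, it is irreducible and Cohen–Macaulay. Since $X$ is smooth, it suffices to show that no fibre has dimension greater than $\dim D-\dim X$.

The fibre over a point of $Y$ is the preimage of $Z$ under an orbit map $G\times G\to Y$. It has the expected dimension, because $\operatorname{codim}_YZ=\operatorname{codim}_X\overline Q$.

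Now $D$ is the preimage of a closed subscheme of $Q\backslash G\times X\times G/Q$, which is proper over $X$. So the locus in $X$ where the fibre is too large is closed. It is stable under $G\times G$ and misses $Y$, so it is empty. ∎

## 3. Proof of Theorem A

We use the following consequence of Nakayama's lemma twice.

**(N)** Let $S'\subset S$ be a closed immersion of finite type $\mathbb Z$-schemes, with $S'$ flat. If it is an equality on all geometric fibres, then $S'=S$.

### Step 1. The conditions for $\mathcal F_\lambda$

These conditions involve only the $G$-torsor underlying $\mathcal E$. In the coordinate $\xi$ they define a closed sub-ind-scheme $M_0$ of the usual affine Grassmannian $\mathrm{Gr}_G$ over $\mathbb Z$. It contains the orbit $G/P_\mu$ of $\xi^\mu$. We claim that $M_0=G/P_\mu$. By (N), applied in the finite type pieces of $\mathrm{Gr}_G$, we may work over an algebraically closed field $k$.

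Suppose $\xi^\nu\in M_0(k)$ with $\nu$ antidominant. Then $\langle\lambda,\nu\rangle\ge\langle\lambda,\mu\rangle$ for all $\lambda\in\Lambda$. As $G_{\rm der}$ is simply connected, $\nu-\mu$ is a sum of simple coroots. Since $\mu$ is minuscule, $\nu=\mu$. By the Cartan decomposition, $M_0$ and $G/P_\mu$ have the same points.

Since $G/P_\mu$ is smooth and homogeneous, it remains to compare tangent spaces at $\xi^\mu$. Let $(1+\varepsilon A)\xi^\mu$ be tangent to $M_0$, with
$$A=H+\sum_\alpha c_\alpha e_\alpha\in\mathfrak g((\xi)),\qquad H\in\mathfrak t((\xi)).$$
For every $v\in F_\lambda\otimes k$ of weight $\gamma$, condition (1) gives
$$\xi^{\langle\gamma-\lambda,\mu\rangle}Av\in F_\lambda\otimes k[[\xi]].\tag{4}$$
This holds separately for each weight component of $Av$.

Choose a nonzero vector $v_\lambda$ of weight $\lambda$. Applying (4) to it shows that $d\lambda(H)\in k[[\xi]]$. As $\Lambda$ generates $X^*(T)$, we get $H\in\mathfrak t[[\xi]]$.

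Let $\alpha>0$. The coroot $\alpha^\vee$ is primitive in the coroot lattice, so some $\lambda=\varpi_i$ has $\langle\lambda,\alpha^\vee\rangle\neq0$ in $k$. Then
$$e_\alpha e_{-\alpha}v_\lambda=\langle\lambda,\alpha^\vee\rangle v_\lambda\ne0.$$
Applying (4) to $v_\lambda$ gives $c_{-\alpha}\in k[[\xi]]$. Applying it to $e_{-\alpha}v_\lambda$ gives $c_\alpha\in\xi^{\langle\alpha,\mu\rangle}k[[\xi]]$.

Thus $A\in\mathfrak g[[\xi]]+\mathrm{Ad}(\xi^\mu)\mathfrak g[[\xi]]$. Our vector is therefore tangent to the $G(k[[\xi]])$-orbit of $\xi^\mu$, which is $G/P_\mu$. This proves the claim.

### Step 2. A chart

A $\mathcal G$-torsor over $R[u]$ is the same as a $G$-torsor with a reduction to $Q$ along $u=0$ [MRR]. Let $\mathcal N$ be the $G/Q$-bundle over $M_0\times\mathbb A^1_z$ that classifies such reductions. It is smooth and projective over $\mathbb Z[z]$.

The divisor $u=0$ in $\operatorname{Spec}R[u,\xi^{-1}]$ is $\operatorname{Spec}R[z^{-1}]$. So $M$ is the subsheaf of $\mathcal N$ on which the reduction is the standard one over $R[z^{-1}]$ and the conditions for the $\mathcal I_\lambda$ hold.

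By Step 1 there is a smooth surjection
$$q:G\times\mathbb A^1_z\times G\to\mathcal N.$$
It sends $(a,z,b)$ to the trivial torsor with its standard reduction, and with the trivialization $g=a\xi^\mu b$ away from $\xi=0$. Put
$$e_\lambda=\bigl(\xi^{-\langle\lambda,\mu\rangle}g\bigr)\big|_{u=0}\in\operatorname{End}(F_\lambda\otimes R).$$
Then $(a,z,b)$ lies in $q^{-1}(M)$ if and only if
$$az^\mu b\in Q(R[z^{-1}])\quad\text{and}\quad e_\lambda(I_\lambda\otimes R)\subset I_\lambda\otimes R\quad\text{for all }\lambda\in\Lambda.\tag{5}$$

Since $\mu$ is antidominant, $z\mapsto z^\mu$ extends to a morphism $\mathbb A^1\to\mathbb A^r$. Define the closed subscheme
$$C=\{(a,z,b):\tilde f(a,z^\mu,b)=0\text{ for all }f\in I_{\varpi_i},\ 1\le i\le r\}.$$
We have $\tilde f(a,z^\mu,b)=(e_\lambda f)(1)$, and elements of $I_\lambda$ vanish at $1$. Hence (5) gives $q^{-1}(M)\subset C$.

### Step 3. Flatness of $C$

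Let $k$ be algebraically closed. By Proposition 2.2, $C_k$ is the base change of $D\to X$ along $\mathbb A^1_k\to X$, $z\mapsto z^\mu$. By Lemma 2.3, $C_k$ is flat over $k[z]$. Where $z\ne0$, it is defined by the condition $az^\mu b\in Q$.

Let $C'\subset C$ be the schematic closure over $\mathbb Z$ of $\{z\ne0,\ az^\mu b\in Q\}$. It is flat over $\mathbb Z$. The closed subscheme $C'_k\subset C_k$ is all of $C_k$ where $z\neq0$, and $z$ is a nonzerodivisor on $C_k$. Hence $C'_k=C_k$.

By (N), $C'=C$. So $C$ is flat over $\mathbb Z$, and its geometric fibres are flat over $k[z]$. The fibrewise criterion shows that $C$ is flat over $\mathbb Z[z]$.

### Step 4. Conclusion

Let $R$ be the coordinate ring of $C$. Its universal point satisfies the first condition in (5), since $C=C'$. It therefore satisfies the second after inverting $z$. As $(F_\lambda/I_\lambda)\otimes R$ has no $z$-torsion, the second condition holds over $R$. Thus $q^{-1}(M)=C$.

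By descent along $q$, the sheaf $M$ is a closed subscheme of $\mathcal N$, flat over $\mathbb Z[z]$. In particular it is projective, and hence closed in $\mathrm{Gr}_{\mathcal G}$. Where $z$ is invertible the reduction is determined by the trivialization, and $M$ is the orbit $G/P_\mu$. After the base change $z\mapsto\pi$, we obtain a flat closed subscheme with this generic fibre. It is therefore the local model.

Finally, let $\mathcal V$ be any representation of $\mathcal G$ on a finite free $\mathbb Z[u]$-module. Over an affine open $\operatorname{Spec}R\subset M$, condition $(*)$ says that the map
$$\xi^{m(\mathcal V)}\mathcal V\otimes R\to\mathcal V_{\mathcal E}[\xi^{-1}]/\mathcal V_{\mathcal E}$$
vanishes. This is true on the orbit $G/P_\mu$, that is, after inverting $z$. The target is flat over $R$, so it has no $z$-torsion, and the map vanishes. ∎

**Example.** Take $Q=B$, $z=0$ and $g=w_2\xi^\mu w_1^{-1}$ with $w_2\not\le w_1$. Choose $i$ with $w_2W_i\not\le w_1W_i$. Let $f(h)$ be the coefficient of the extremal vector $v_{w_2\varpi_i}$ in $hv_{w_1\varpi_i}$. Then $f\in I_{\varpi_i}$, while $\tilde f=\pm1$ at our point. So this one equation excludes the point.

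This applies to Sauermann's permissible, non-admissible elements; her dominant coweight is our $-\mu$. In both examples $w_2$ has a single right descent. One can take $i=5$ for $E_6$ and $i=3$ for $E_7$.

## 4. Proof of Theorem B

### 4.1. Notation

Put $K=\breve F$, with integers $O_K$ and $\operatorname{val}(\pi)=1$. The group $G_K$ is quasi-split. Let $S\subset T$ be the maximal split subtorus and $W_0$ the relative Weyl group. All Borel subgroups below are defined over $K$ and contain $T$.

Let $\mathsf P=\mathcal G(O_K)$, and let $\mathsf I\subset\mathsf P$ be the Iwahori subgroup of an alcove $\mathfrak a$ in the apartment of $S$. We use the standard structure of the Iwahori–Weyl group $\widetilde W$ [HR]:

* It contains the translations $t^\nu$ for $\nu\in X_*(T)_\Gamma$. We normalize them by $\operatorname{val}\chi(t^\nu)=\langle\chi,\nu\rangle$ for $\chi\in X^*(T)^\Gamma$.
* The kernel of the Kottwitz map $\kappa:\widetilde W\to\pi_1(G)_\Gamma$ is the affine Weyl group of a reduced root system $\Sigma$. The roots of $\Sigma$ are positive multiples of the relative roots.
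* We have $\mathsf I\backslash G(K)/\mathsf I=\widetilde W$ and $\mathsf P\backslash G(K)/\mathsf I=W_{\mathsf P}\backslash\widetilde W$, for a finite standard parabolic subgroup $W_{\mathsf P}$.

For a Borel subgroup $B$, let $\mu_B\in X_*(T)_\Gamma$ be the image of the $B$-antidominant representative of $\mu$. Then
$$\mathrm{Adm}(\mu)=\{x\in\widetilde W:x\le t^{\mu_B}\text{ for some }B\}.$$

### 4.2. Three facts about the Bruhat order

**Lemma 4.1.** *Let $a,b,c,x\in\widetilde W$.*

*(a) If $ac\le bc$ and $\ell(ac)=\ell(a)+\ell(c)$, then $a\le b$.*

*(b) If $U$ is the unipotent radical of a Borel subgroup and $U(K)\,b\,\mathsf I$ meets $\mathsf Ia\mathsf I$, then $b\le a$.*

*(c) There is a Borel subgroup $B$, depending on $x$, such that for all sufficiently regular $B$-antidominant $\nu$ and all $B$-positive coroots $\beta$ of $\Sigma$,*
$$\ell(xt^\nu)=\ell(x)+\ell(t^\nu)\qquad\text{and}\qquad xt^{\nu+\beta}\le xt^\nu.$$

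*Proof.* (a) We use the cancellation rule from [Sa, §3.3]: if $w'\le w$ and $s$ is simple, then $\min(w',w's)\le ws$. The case $\ell(c)=0$ is clear. Otherwise write $c=c's$ with $\ell(c')<\ell(c)$. Then $ac'<ac$, so the rule gives $ac'\le bc'$. Also $\ell(ac')=\ell(a)+\ell(c')$. Now use induction.

(b) Suppose $n\dot b\in\mathsf Ia\mathsf I$ with $n\in U(K)$. Choose $h\in S(K)$ with $hnh^{-1}\in\mathsf I$. Then
$$h\dot b\in\mathsf Ih\mathsf Ia\mathsf I\subset\bigcup_{a'\le a}\mathsf Iha'\mathsf I.$$
Hence $b=a'$ for some $a'\le a$.

(c) Fix $v\in\mathfrak a$, and choose a closed Weyl chamber containing the vector $v-x^{-1}v$. Choose $B$ so that, for $B$-antidominant $\nu$, the element $t^\nu$ translates by a vector in this chamber. Every root is then monotone along the sequence $x^{-1}v,\ v,\ t^\nu v$. So no wall is crossed twice, and the lengths add.

Let $w\in W_0$ be the image of $x$, so that $xt^{\nu+\beta}=t^{w\beta}xt^\nu$. For sufficiently regular $\nu$, at least two walls orthogonal to $w\beta$ separate $xt^\nu\mathfrak a$ from $\mathfrak a$. The translation $t^{w\beta}$ moves $xt^\nu\mathfrak a$ back across the nearest two, and it is the product of the reflections in them. Each reflection in turn is in a wall separating the current alcove from $\mathfrak a$. So each lowers the element in the Bruhat order. ∎

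### 4.3. A criterion for admissibility

For a Borel subgroup $B$ and a $B$-dominant $\chi\in X^*(T)^\Gamma$, put
$$\mathcal H_{\chi,B}=\{f\in O_K[\mathcal G]: f(hb)=\chi(b)f(h)\text{ on }G_K\times B\},$$
with $\mathcal G$ acting by left translation. This is the parahoric induced module over $O_K$ for the pair $(-\chi,B^-)$. Its largest $\mu$-weight is $-\langle\chi,\mu_B\rangle$.

For each $B$, fix a finite set $\Lambda_B$ generating the rational cone of $\Gamma$-invariant $B$-dominant characters.

**Proposition 4.2.** *Assume that $\pi_1(G)_\Gamma$ is torsion-free. Suppose that $g\in G(K)$ satisfies*
$$\pi^{-\langle\chi,\mu_B\rangle}\mathcal H_{\chi,B}\subset g\,\mathcal H_{\chi,B}\qquad\text{for all }B\text{ and all }\chi\in\Lambda_B.\tag{6}$$
*Then $g\in\mathsf P\,\mathrm{Adm}(\mu)\,\mathsf P$.*

*Proof.* Condition (6) depends only on $\mathsf Pg\mathsf P$. So we may assume that $g=\dot x$ represents some $x\in\widetilde W$. Choose $B=TU$ as in Lemma 4.1(c). Applying $\dot x^{-1}$ to (6) and evaluating at $1$ gives
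$$\operatorname{val}f(\dot x)\ge\langle\chi,\mu_B\rangle\qquad(\chi\in\Lambda_B,\ f\in\mathcal H_{\chi,B}).\tag{7}$$

*A generic Gauss decomposition.* For $\chi\in\Lambda_B$, let $\Delta_\chi\in K[G]$ be the regular function with $\Delta_\chi(n^-tn)=\chi(t)$ on the big cell $U^-TU$. Choose $c_\chi\in\mathbb Z$ so that
$$f_\chi(h)=\pi^{c_\chi}\Delta_\chi(\dot x^{-1}h)$$
lies in $O_K[\mathcal G]$ and is nonzero modulo $\pi$. Then $f_\chi\in\mathcal H_{\chi,B}$ and $f_\chi(\dot x)=\pi^{c_\chi}$. By (7), $c_\chi\ge\langle\chi,\mu_B\rangle$.

The scheme $\mathcal G$ is smooth with irreducible special fibre, and the residue field of $K$ is algebraically closed. So finitely many functions that are nonzero modulo $\pi$ take unit values at a common point of $\mathsf P$. Apply this to the $f_\chi$ and to one further function vanishing outside $\dot xU^-TU$. We obtain $p\in\mathsf P$ such that all $f_\chi(p)$ are units and
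$$\dot x^{-1}p=n^-tn,\qquad n^-\in U^-(K),\quad t\in T(K),\quad n\in U(K).\tag{8}$$

Write $t^{-\eta}$ for the class of $t$ in $\widetilde W$. Since $f_\chi(p)$ is a unit, $c_\chi=\langle\chi,\eta\rangle$. Therefore
$$\langle\chi,\eta-\mu_B\rangle\ge0\quad\text{for every $\Gamma$-invariant $B$-dominant }\chi.$$
In particular $\eta-\mu_B$ pairs to zero with $X^*(G)^\Gamma$. Its image in $\pi_1(G)_\Gamma$ is thus torsion, and hence zero. So $\eta-\mu_B$ lies in the coroot lattice of $\Sigma$, and the inequalities show that
$$\eta-\mu_B\text{ is a sum of $B$-positive coroots of }\Sigma.\tag{9}$$

*A long Bruhat inequality.* Take $\zeta\in X_*(S)$ that is $B$-antidominant and sufficiently regular. Then $\zeta(\pi)^{-1}n^{-1}\zeta(\pi)\in\mathsf I$. By (8),
$$p\,n^{-1}\zeta(\pi)=(\dot xn^-\dot x^{-1})\,\dot x\,t\,\zeta(\pi).$$
The left side lies in $\mathsf Pt^\zeta\mathsf I$, hence in $\mathsf Iyt^\zeta\mathsf I$ for some $y\in W_{\mathsf P}$. Lemma 4.1(b), applied to $\dot xU^-\dot x^{-1}$, gives
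$$xt^{\zeta-\eta}\le yt^\zeta.$$
By (9) and repeated use of Lemma 4.1(c), $xt^{\zeta-\mu_B}\le xt^{\zeta-\eta}$. Hence
$$x\cdot t^{\zeta-\mu_B}\le(yt^{\mu_B})\cdot t^{\zeta-\mu_B}.$$

*Cancellation.* The lengths on the left add, by Lemma 4.1(c). So Lemma 4.1(a) gives $x\le yt^{\mu_B}$. By the subword property, $x=y'x'$ with $y'\le y$ and $x'\le t^{\mu_B}$. Then $y'\in W_{\mathsf P}$ and $x'\in\mathrm{Adm}(\mu)$. ∎

### 4.4. End of the proof

By [LRVW], $\mathbb M_{\mathcal G,\mu}\subset\mathbb M^J_{\mathcal G,\mu}$ for every $J$. Since our $J$ contains $J_{\min}$, the generic fibres agree by [LRVW, Theorem 1.4]. Neither statement assumes tameness.

As $\mathbb M_{\mathcal G,\mu}$ is a closed sub-v-sheaf of the Grassmannian, it remains to show that it contains every geometric point of the special fibre of $\mathbb M^J_{\mathcal G,\mu}$. Such a point lies in the Schubert cell of some $x\in\widetilde W$. The defining conditions are invariant under the positive loop group, so the point $\dot x$ satisfies them too.

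Consider $\mathcal V_{\chi,B}$ with $\chi$ invariant under $\Gamma$. The bound in [LRVW, Definition 1.1] has one exponent for each inertia conjugate of $\mu$. For this module the exponents coincide, so in the special fibre the bound is $(*)$ with $\xi=\pi$.

The module $\mathcal V_{\chi,B}$ is the restriction of scalars of an induced module over a finite extension, and induction commutes with flat base change. So after base change to $O_K$, it has as a direct summand a finite free scalar extension of the corresponding induced module over $O_K$. By faithful flatness, the bound holds for that induced module.

As $(\chi,B)$ varies, this gives (6) for $g=\dot x$ and suitable generating sets $\Lambda_B$. By Proposition 4.2, the cell of $x$ lies in the admissible locus. That locus is the special fibre of $\mathbb M_{\mathcal G,\mu}$, by [AGLR, Theorem 1.5], and by [HRi, Theorem 6.12] in equal characteristic. This proves Theorem B. ∎
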